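# Brownian limit and sharp return exponents for balanced excited random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini, Kozma and Schapira proved that the balanced excited random walk $M(2,2)$ on $\mathbb Z^4$ is transient, with a logarithmic bound on its return probability. We prove that its range obeys a strong law with a positive limit, that it converges to a nondegenerate Brownian motion, and that it returns to the origin after time $n$ with probability at most $n^{-1+o(1)}$. The corresponding results hold for every multi-excited walk $M(d_1,\dots,d_m)$ in dimension $d\ge3$ with some $d_i\ge 2$. We also prove that $M(1,\dots,1)$ is transient for $d\ge4$.

## 1. Introduction

Let $d=d_1+\dots+d_m$ with $m\ge2$ and all $d_i\ge1$. Split $\{1,\dots,d\}$ into consecutive blocks $I_1,\dots,I_m$ of sizes $d_1,\dots,d_m$. A step of *type $i$* is uniform on $\{\pm e_k:k\in I_i\}$. The walk $M(d_1,\dots,d_m)$, denoted by $S$, starts at $0\in\mathbb Z^d$, and its $j$-th departure from any site has type $\min(j,m)$. Let $T_i(n)$ count the steps of type $i$ among the first $n$ steps. Then $T_1(n)=|\{S_0,\dots,S_{n-1}\}|$ is the size of the range.

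### Previous results

Benjamini, Kozma and Schapira [2] introduced these walks. They proved that $M(2,2)$ is transient by showing that
$$\mathbb P(0\in\{S_n,\dots,S_{2n}\})\le C(\log\log n/\log n)^2 .$$
They raised the cases $M(2,1,1)$ and $M(1,\dots,1)$, remarking that the latter seems nontrivial even for very large $d$.

Peres, Schapira and Sousi [12] proved that $M(1,2)$ is transient. Peres and Qin [11] recently proved that $M(2,1)$ is transient. They also showed that its Green function decays faster than any power of the logarithm, and that its range is linear up to logarithmic factors. For a variant with two overlapping blocks, transience in dimensions $d\ge3$ follows from [4, 11, 13]. For three of those variants, Qin [13] obtained the return bound $C\exp(-c(\log n)^{1/4})$ and the escape rate $n^{1/2+o(1)}$. In the plane, Angel, Holmes and Ramírez [1] proved that $M(1,1)$ has sublinear range.

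To my knowledge, no law of large numbers for the range, scaling limit or polynomial return bound was known for $M(2,2)$, $M(2,1)$ or $M(1,2)$, and the multi-excited questions of [2] were open.

### New results

**Theorem 1.** *Let $d\ge3$ and $\max_i d_i\ge2$.*

*(a) There are constants $\theta_1,\dots,\theta_m>0$ such that $T_i(n)/n\to\theta_i$ almost surely. In particular, the range is asymptotic to $\theta_1n$.*

*(b) The process $(S_{\lfloor nt\rfloor}/\sqrt n)_{t\ge0}$ converges in law to a Brownian motion with independent coordinates. The coordinates in $I_i$ have variance $\theta_i/d_i$ per unit time.*

*(c) As $n\to\infty$,*
$$\sup_x\mathbb P(S_n=x)=n^{-d/2+o(1)},\qquad \sup_x\mathbb P(S_t=x\text{ for some }t\ge n)=n^{1-d/2+o(1)} .$$

*(d) Almost surely, $|S_n|=n^{1/2+o(1)}$.*

**Theorem 2.** *For $d\ge4$, the walk $M(1,\dots,1)$ is transient. In fact, its projection on the first $d-1$ coordinates tends to infinity almost surely.*

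Thus **every walk $M(d_1,\dots,d_m)$ in dimension $d\ge4$ is transient**. In dimension three, only $M(1,1,1)$ is left open. We do not prove Theorem 1 for $M(1,\dots,1)$.

### Method

An estimate of Alexandrov–Bakelman–Pucci type shows that the walk rarely meets its distant past while it is using at least three coordinates (Section 3). Such estimates were applied to balanced random environments by Lawler [7].

The main step shows that all stationary versions of the walk that use at least three coordinates have the same covariance (Section 4). It rests on the fact, noted in the plane in [1], that the sum of the coordinates is a simple random walk. We use local points of increase of this sum (compare [10]) as a substitute for the cut times of [3].

Section 5 excludes degenerate behaviour. Sections 6 and 7 deduce a central limit theorem that is uniform over sparse pasts, and iterate it over scales. Stopping when the past ceases to be sparse is also a feature of [13].

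## 2. Set-up

We write $|\cdot|$ for the supremum norm, and use it for distances and for balls $B(x,r)$. For a path $X$, we write $X[u,v]=\{X_t:u\le t\le v\}$, and similarly for other intervals. An event holds *with overwhelming probability* (w.o.p.) as $n\to\infty$ if it fails with probability $O(n^{-k})$ for every $k$. Constants $c,C>0$ may change from line to line.

### The observed walk

We treat both theorems through a process $X$ in $\mathbb Z^D$, where $D\ge3$.

* **Case I (Theorem 1).** Put $D=d$ and $X=Y=S$.
* **Case II (Theorem 2).** Put $D=d-1$. Let $Y_0,Y_1,\dots$ be the successive sites from which $S$ makes a step of type less than $m$. Let $X_t$ be the projection of $Y_t$ on the first $D$ coordinates. Runs of type $m$ steps are almost surely finite, since such a run is a simple random walk inside a finite set.

In both cases, every site visited by $S$ appears as some $Y_t$ at its first visit.

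We drive the walk by i.i.d. variables $\omega_t=(\varepsilon_t,\zeta_t)$, where $\varepsilon_t$ is a fair sign independent of $\zeta_t$. In Case I, $\zeta_t$ selects a uniform coordinate in each block. In Case II, $\zeta_t$ is an infinite sequence of fair signs, used for the run of type $m$ steps that follows step $t$ of $X$. Let $\nu$ be the law of $\omega_t$, and let $\mathcal F_t=\sigma(\omega_u:u<t)$. Then
$$X_{t+1}-X_t=\varepsilon_te_{a_t},\qquad \varepsilon_t\text{ is independent of }(\mathcal F_t,a_t),\tag{1}$$
where $a_t\in\{1,\dots,D\}$. The sum $H_t$ of the coordinates of $X_t$ is a simple random walk. Let $Q(n)=\sum_{0\le t<n}e_{a_t}$ record how often each coordinate is used.

We often condition on a finite *history* of the walk, and shift time and space so that the present time is $0$ and $X_0=0$. We then write $A=X(-\infty,0)$ for the finite set of earlier positions. The original walk has the empty history. **All estimates are uniform in the history unless stated otherwise.**

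Let $\hat X,\hat a,\hat Q$ refer to the walk with empty history, viewed as functions of the driving sequence. The definition of the model gives the *locality property*
$$X[u,u+k]\cap X(-\infty,u)=\emptyset\quad\Longrightarrow\quad a_{u+k}=\hat a_k(\omega_u,\dots,\omega_{u+k}).\tag{2}$$
In Case II, this holds because a line in direction $e_d$ above a point not yet visited by $X$ contains no visited site.

Call a time $t$ *$s$-spread* if $a_t,\dots,a_{t+s-1}$ take at least three values. Otherwise call it *$s$-flat*.

### Standard tools

By (1), both $X_t$ and $\|X_t\|_2^2-t$ are martingales. The inequalities of Doob and Azuma give
$$\mathbb P\Big(\max_{0\le t\le n}|X_t|\ge\lambda\sqrt n\Big)\le\min\big(\lambda^{-2},\,2De^{-\lambda^2/2}\big).\tag{3}$$
We also use the following results.

* *Martingale central limit theorem* [5, Theorem 7.1.4], [6, Chapter 3]. Consider a sequence of martingales started at $0$ with uniformly bounded increments. If the quadratic covariation matrix at time $n$, divided by $n$, converges in probability to a constant matrix $\Sigma$, then the value at time $n$, divided by $\sqrt n$, converges in law to $N(0,\Sigma)$. If the corresponding convergence to $t\Sigma$ holds at time $\lfloor nt\rfloor$ for every $t$, then the rescaled paths converge to Brownian motion. For $X$, the quadratic covariation is $\operatorname{diag}Q(n)$.
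* *Brenier–McCann theorem* [9]. If $\mu,\mu'$ are probability measures on $\mathbb R^3$ and $\mu$ is absolutely continuous, there is a convex $\varphi:\mathbb R^3\to\mathbb R\cup\{\infty\}$ whose gradient pushes $\mu$ forward to $\mu'$.
* *Simple random walk estimates* [8]. A one-dimensional walk, possibly lazy, stays positive (or nonnegative) for $n$ steps with probability of order $n^{-1/2}$. In dimension at least two, the probability of no return in $n$ steps is at least $c/\log n$. For large $r$ and $n\ge r$, a planar walk started outside $B(0,6r)$ avoids $B(0,2r)$ for $n$ steps with probability at least $c/\log n$.

## 3. Sparse sets are rarely visited at spread times

This section uses only (1). For a finite set $\Gamma\subset\mathbb Z^D$, let $\|\Gamma\|$ be the largest cardinality of a projection of $\Gamma$ on three coordinates.

**Lemma 3.** *For all $s,L\ge1$,*
$$\mathbb E\,\#\{0\le t<L:\ X_t\in\Gamma,\ t\text{ is $s$-spread}\}\le Cs^2\|\Gamma\|^{1/3}L^{1/2}.$$

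*Proof.* Fix three coordinates, and let $\pi$ be the projection on them. Let $E_t$ be the event that all three occur among $a_t,\dots,a_{t+s-1}$. Put $b=|\pi\Gamma|$, which we may assume positive, and $\Lambda=[0,b^{1/3}]^3$. Choose a convex $\varphi$ whose gradient pushes the uniform law on $\Lambda$ to the uniform law on $\pi\Gamma$. The function
$$\psi(x)=\sup_{\xi\in\Lambda}\,(\xi\cdot x-\varphi(\xi))$$
is finite, convex and $3b^{1/3}$-Lipschitz.

Let $x\in\pi\Gamma$. The set of $\xi\in\Lambda$ with $\nabla\varphi(\xi)=x$ has volume $1$. So it contains points $\xi,\xi'$ whose difference $v$ satisfies $|v|\ge1/2$. Both attain the supremum defining $\psi(x)$. Hence, for all $z$,
$$\psi(x+z)-\psi(x)\ge\max(\xi\cdot z,\xi'\cdot z)=\tfrac12(\xi+\xi')\cdot z+\tfrac12|v\cdot z| .$$
Take $z=\pi(X_{t+s}-X_t)$. Given $\mathcal F_t$, it has mean zero. Moreover, $|v\cdot z|\le s|v|$, and orthogonality of increments gives
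$$\mathbb E[(v\cdot z)^2\mid\mathcal F_t]\ge|v|^2\,\mathbb P(E_t\mid\mathcal F_t).$$
Using Jensen's inequality when $X_t\notin\Gamma$, we obtain
$$\mathbb E[\psi(\pi X_{t+s})-\psi(\pi X_t)]\ge\frac1{4s}\,\mathbb P(E_t,\ X_t\in\Gamma).$$
The sum of the left side over $0\le t<L$ equals
$$\sum_{0\le j<s}\mathbb E[\psi(\pi X_{L+j})-\psi(\pi X_j)]\le3sb^{1/3}L^{1/2}.$$
Finally, sum over the choices of three coordinates. ∎

**Lemma 4.** *For integers $r,s,M\ge1$ and $L\ge r^2$,*
$$\mathbb E\,\#\{0\le t<M:\ t\text{ is $s$-spread},\ \operatorname{dist}(X_t,X[0,t-L])\le r\}\le Cs^2M(r^2/L)^{1/6}.$$

*Proof.* For each counted $t$, there are $u\ge0$ and $\ell=2^kL<M$, with $k\ge0$, such that $|X_t-X_u|\le r$ and $\ell\le t-u<2\ell$. If $t\in[j\ell,(j+1)\ell)$, then $X_t$ lies in the $r$-neighbourhood $\Gamma_j$ of $X[\max(0,(j-2)\ell),j\ell]$. This set is $\mathcal F_{j\ell}$-measurable.

Cut that stretch of path into pieces of duration at most $r^2$. By (3),
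$$\mathbb E\|\Gamma_j\|\le C(\ell/r^2)r^3=Cr\ell.$$
By Lemma 3, applied conditionally, and Jensen's inequality, each $j$ contributes at most $Cs^2r^{1/3}\ell^{5/6}$. There are at most $2M/\ell$ values of $j$. Summing over $k$ gives the claim. ∎

## 4. Stationary versions have a unique covariance

Let $(\omega_t,a_t)_{t\in\mathbb Z}$ be a stationary sequence, and now put $\mathcal F_t=\sigma(\omega_u,a_u:u<t)$. Define the two-sided path by $X_0=0$ and $X_{t+1}-X_t=\varepsilon_te_{a_t}$. Call the sequence *admissible* if:

* **(S1)** $\omega_0$ has law $\nu$ and is independent of $\mathcal F_0$, and $\varepsilon_0$ is independent of $(\mathcal F_0,a_0)$;
* **(S2)** the locality property (2) holds almost surely;
* **(S3)** almost surely, $a_0,a_1,\dots$ take at least three values.

Every shift-invariant event agrees almost surely with an event in $\mathcal F_0$. So (S1), which can be tested on countably many functions, survives conditioning on the invariant $\sigma$-field. Therefore almost every ergodic component of an admissible sequence is admissible.

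**Proposition 5.** *The vector $p=\mathbb E\,e_{a_0}$ is the same for all ergodic admissible sequences.*

*Proof.* Fix such a sequence. We show that $p$ is determined by the law of the walk with empty history. Constants in this proof may depend on the sequence.

**Step 1: exposed times.** For an integer $R$, define the $\mathcal F_0$-measurable event
$$G_R=\{H_u<0\text{ for every }u<0\text{ such that }u\ge-R^2\text{ or }|X_u|\le R\}.$$
We claim that
$$\mathbb P(G_R)\ge c/R\quad\text{for all large }R.\tag{4}$$

Lemma 4 applies by (S1). Divide it by $M$, let $M\to\infty$, and use stationarity. For $L\ge r^2$, this gives
$$\mathbb P\big(\operatorname{dist}(0,X(-\infty,-L])\le r\big)\le\mathbb P(0\text{ is $s$-flat})+Cs^2(r^2/L)^{1/6}.\tag{5}$$
The first term on the right tends to $0$ as $s\to\infty$, by (S3).

By the ergodic theorem, the martingale central limit theorem and stationarity, $X_{\lfloor y^2t\rfloor}/y$ converges as $y\to\infty$ to a two-sided Brownian motion $W$. Its covariance $\operatorname{diag}p$ has rank at least three. Let $\sigma_y=\min\{t\ge0:H_t=y\}$. Jointly with the path, $\sigma_y/y^2$ converges to the first positive time $\sigma$ at which the coordinates of $W$ sum to $1$.

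Choose an integer $\rho$ such that $\mathbb P(|X_{\sigma_y}|\le\rho y)\ge0.9$ for large $y$. By (5), there is $K$ such that $X(-\infty,-Ky^2]$ avoids $B(0,(\rho+1)y)$ with probability at least $0.9$. The point $W_\sigma$ is nonzero and independent of $W[-K,0]$. Since points are polar for $W$, we have $\operatorname{dist}(W_\sigma,W[-K,0])>0$ almost surely. Hence there is $\delta\in(0,1)$ such that, for all large $y$,
$$\mathbb P\big(\operatorname{dist}(X_{\sigma_y},X(-\infty,0])>\delta y,\ \ \delta y^2\le\sigma_y\le y^2/\delta\big)\ge\tfrac12 .$$

For $y\in[R/\delta,2R/\delta]$, this event implies that $G_R$ holds for the sequence shifted to time $\sigma_y$, and that $1\le\sigma_y\le4R^2/\delta^3$. The times $\sigma_y$ are distinct. By stationarity, $4R^2\delta^{-3}\,\mathbb P(G_R)\ge R/2$. This proves (4).

**Step 2: comparison with the empty history.** Let $V_L=\{H_u\ge0\text{ for }0\le u\le L\}$. Fix $\eta\in(0,1/2)$, and call $L\ge2$ *bad* if
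$$\mathbb P\big(|\hat Q(L)/L-p|>\eta\ \big|\ V_L\big)>\eta .$$

Let $T$ be the first positive time at which $H=-1$. Then $\mathbb E[T\wedge L]\le C\sqrt L$. Doob's inequality for $\hat X$ stopped at $T\wedge L$ gives
$$\mathbb P\Big(V_L,\ \max_{u\le L}|\hat X_u|>R\Big)\le C\sqrt L/R^2 .$$
Take $R=\lceil\lambda\sqrt L\rceil$, with $\lambda\ge1$ large in terms of $\eta$. For bad $L$, the event
$$V_L'=V_L\cap\{|\hat Q(L)/L-p|>\eta\}\cap\Big\{\max_{u\le L}|\hat X_u|\le R\Big\}$$
then has probability at least $c/\sqrt L$. It is independent of $\mathcal F_0$. By (4), $\mathbb P(G_R\cap V_L')\ge c/L$ for all bad $L\ge L_0$.

On $G_R\cap V_L'$, the set $\hat X[0,L]$ is disjoint from $X(-\infty,0)$. Induction on time, using (S2), shows that $X=\hat X$ on $[0,L]$.

Let $E_L$ be the event that $G_R\cap V_L'$ holds for the sequence shifted to time $-L$. On $E_L$,
$$\Big|\frac1L\sum_{-L\le t<0}e_{a_t}-p\Big|>\eta .$$
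By the ergodic theorem, almost surely only finitely many $E_L$ occur.

**Step 3: bad lengths are rare.** We claim that
$$\sum_{L\text{ bad}}\frac1{L\log L}<\infty.\tag{6}$$

On $E_L$, we have $H_u<H_{-L}$ for $-2L\le u<-L$, and $H_u\ge H_{-L}$ for $-L\le u\le0$. Hence $\mathbb P(E_L)\le C/L$. For $L<L'$, we also have
$$\mathbb P(E_L\cap E_{L'})\le\begin{cases}C/(LL')&\text{if }L'\ge4L,\\ C/(L(L'-L))&\text{if }L'<4L.\end{cases}$$
To see this in the first case, use the intervals
$$[-2L',-L'],\quad[-L',-L'/2],\quad[-2L,-L],\quad[-L,0].$$
In the second case, put $k=\lfloor(L'-L)/3\rfloor$ and use
$$[-2L',-L'],\quad[-L',-L'+k],\quad[-L-k,-L],\quad[-L,0].$$
The increments of $H$ in the four intervals are independent. On each interval, $H$ stays on one side of its value at an endpoint. For an interval of length $\ell$, this has probability at most $C(1+\ell)^{-1/2}$.

Summing over bad $L\in[L_0,N]$, put
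$$Z_N=\sum\frac{\mathbf 1_{E_L}}{\log L},\qquad w_N=\sum\frac1{L\log L}.$$
Then $\mathbb EZ_N\ge cw_N$, and
$$\mathbb EZ_N^2\le Cw_N^2+C\sum_L\frac1{L\log^2L}\Big(1+\sum_{1\le j<3L}\frac1j\Big)\le C(w_N^2+w_N).$$
If $w_N\to\infty$, the Paley–Zygmund inequality shows that $Z_N\to\infty$ with positive probability. This contradicts Step 2 and proves (6).

**Step 4: conclusion.** Suppose that two ergodic admissible sequences have vectors $p\ne p'$. Take $\eta<\frac12\min(1,|p-p'|)$. The law of $\hat Q(L)$ given $V_L$ depends only on $\nu$. So every $L\ge2$ is bad for $p$ or for $p'$. This contradicts (6), because $\sum_L1/(L\log L)=\infty$. ∎

## 5. Flat times are rare

For a given history, put
$$f_M(s)=\frac1M\,\mathbb E\,\#\{0\le t<M:t\text{ is $s$-flat}\}.$$
This is nonincreasing in $s$.

A *cube* is a set $z+\{0,1\}^d$ with $z\in\mathbb Z^d$. Call $u$ a *corner time* if $Y_u$ lies in a cube that contains no $Y_v$ with $v<u$.

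**Lemma 6.** *There are $s_0,c_0>0$ with the following property. At a corner time $u$, any given coordinate $k\le D$ occurs among $a_u,\dots,a_{u+s_0-1}$ with conditional probability at least $c_0$. In Case II, all $D$ coordinates occur with conditional probability at least $c_0$.*

*Proof.* Choose $k_i\in I_i$ for each $i$. Let $\phi_i$ be the move that flips coordinate $k_i$ within the unvisited cube. Define sequences of moves by $P_0=\emptyset$ and $P_i=P_{i-1}\phi_iP_{i-1}\phi_i$.

By induction, $P_i$ is a legal path for $S$ in an unvisited face spanned by $k_1,\dots,k_i$, it ends at its starting point, and it departs from that point exactly $i$ times. Indeed, the two copies of $P_{i-1}$ lie in disjoint faces, and each $\phi_i$ is an $i$-th departure.

Each legal move has probability at least $1/(2d)$. Use $P_m$ in Case I and $P_{m-1}$ in Case II. ∎

**Lemma 7 (Case I).** *Fix an integer $\kappa\ge2$. W.o.p. as $s\to\infty$, there is no $s$-flat time $t\in[0,s^\kappa]$ with $S[t,t+s]\cap A=\emptyset$.*

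*Proof.* Put $N=2s^\kappa$ and $b=\lfloor s^{1/8}\rfloor$. Realize the type $i$ steps from time $0$ onwards as the increments of a simple random walk $U_i$ in $\mathbb Z^{d_i}$, with $U_1,\dots,U_m$ independent. At a stopping time of $S$, the unused increments again form independent simple random walks, independent of the past.

The following statements hold w.o.p. for the first $N$ steps of each walk.

1. Any $b$ consecutive steps of $S$ include a step of type $m$.
2. Any $b$ consecutive steps of $U_i$ use all coordinates of $I_i$.
3. If $d_i\ge2$, then $U_i$ visits no point more than $b$ times.
4. On any time interval of length $k\ge b$, the path of $S$ has diameter between $\sqrt{k/b}$ and $\sqrt{kb}$.

For statement 1, note that after any history the next $m2^d$ steps stay in one cube with probability at least $(2d)^{-m2^d}$. Some vertex is then left $m$ times, so a step of type $m$ occurs. Statement 2 is immediate. Statement 3 follows from the no-return estimate and the Markov property. The upper bound in statement 4 follows from (3). For the lower bound, $H$ stays within distance $d\sqrt{k/b}$ of its initial value for $k$ steps with probability at most $Ce^{-cb}$.

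Assume statements 1–4, and suppose that $t$ is as in the lemma. By statements 1 and 2, the window $[t,t+s]$ uses all coordinates of $I_m$. Thus $d_m\le2$.

*Suppose that $d_m=1$.* Choose $j<m$ with $d_j\ge2$. By flatness and statement 2, the window has fewer than $b$ steps of type $j$. So it has a subinterval of length at least $s/b-1$ with no such step. On this subinterval, the coordinates in $I_j$ are constant.

Consider the sites from which a type $m$ step is made during the subinterval. They lie outside $A$, so a type $j$ step was made from each of them at a nonnegative time. By statement 3, there are at most $b$ of them. By statement 1, the subpath stays within distance $b$ of these sites, so its diameter is at most $3b^2$. But statement 4 gives diameter at least $b^3/2$. This is a contradiction for large $s$.

*Suppose that $d_m=2$.* All steps in the window have type $m$. By statement 3, they start from at least $s/b$ distinct sites. A type $1$ step was made from each of these sites during $[0,N]$. Put $r=\lceil\sqrt{sb}\rceil$, and let $x^{(m)}$ denote the last two coordinates of $x$. By statement 4, these sites lie in one of $O(N^3)$ sets of the form
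$$F=\{x:\ x_1=h,\ |x^{(m)}-y|\le r\}.$$
We have $s/b>b^2\sqrt s$. So it suffices to show that, for each fixed $F$, w.o.p. at most $b^2\sqrt s$ steps of type $1$ start in $F$ during $[0,N]$.

Condition on the past at a time when such a step is about to be made. Let $U_1',U_m'$ be the walks formed by the unused increments, started at $0$. Consider three events:

* the first coordinate of $U_1'(u)$ is positive for $1\le u\le r^2b$;
* $|U_m'(u)|>2r$ for $r^2\le u\le N$;
* statement 1 holds for the next $N$ steps of $S$.

The first two events are independent. The first has probability at least $c/(r\sqrt b)$. The second has probability at least $c/\log N$, since $\mathbb P(|U_m'(r^2)|>6r)\ge c$. The third holds w.o.p. So all three occur with probability at least $c/(b\sqrt s\log s)$.

When they occur, $S$ avoids $F$ during the next $N$ steps. For the first $r^2b$ steps, its first coordinate differs from $h$. Afterwards it has made at least $r^2$ steps of type $m$, and the second event applies.

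The number of type $1$ steps from $F$ during $[0,N]$ is therefore dominated by a geometric variable. It exceeds $b^2\sqrt s$ with probability at most $C\exp(-cb/\log s)$. ∎

**Lemma 8 (Case II).** *For $M\ge s\ge1$,*
$$f_M(s)\le Cs^{-1/20}+\frac2M\,\mathbb E\,\#\{0\le v<M+s:\operatorname{dist}(X_v,A)\le1\}.$$

*Proof.* We may assume that $s$ is large. Put $r=\lceil s^{0.6}\rceil$ and $L=\lceil s^{1.5}\rceil$. Write $X^k$ for the $k$-th coordinate of $X$. Call a corner time $u\ge0$

* *late* if $\operatorname{dist}(X_u,X[0,u-L])\le2r+2$;
* *crowded* if, for some $k\le D$, more than $s^{0.8}$ corner times $v\in[u,u+L)$ satisfy $|X_v^k-X_u^k|\le1$.

Being a late corner time is $\mathcal F_u$-measurable. By Lemma 6, such a time is $s_0$-spread with conditional probability at least $c_0$. So Lemma 4 bounds the expected number of late corner times below $2M$ by $CMs^{-1/20}$.

Next, condition on $\mathcal F_u$, and fix $k$ and $y\in\mathbb Z$. The process $|X^k-y|$ gains $1$ at each step in coordinate $k$ made from level $y$, and has mean increment zero at all other steps. So the expected number of these steps during $[u,u+L+s_0)$ is at most $\sqrt{L+s_0}$. By Lemma 6, each corner time at level $y$ is followed within $s_0$ steps by such a step, with conditional probability at least $c_0$. Hence the expected number of corner times in $[u,u+L)$ at level $y$ is at most $C\sqrt L$. By Markov's inequality, $u$ is crowded with probability at most $C\sqrt L/s^{0.8}\le Cs^{-1/20}$.

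For $v\ge0$, let $\gamma(v)\le v$ be the first time, possibly negative, at which $Y$ visits the cube $Y_v+\{0,1\}^d$. It is a corner time. Each site occurs at most $D$ times in the sequence $Y$, so $\gamma$ is at most $D2^d$-to-one.

Call $v$ *exceptional* if $\gamma(v)$ is negative, late or crowded. If $\gamma(v)<0$, then $\operatorname{dist}(X_v,A)\le1$. Therefore the expected number of exceptional $v<M+s$ is at most
$$CMs^{-1/20}+\mathbb E\,\#\{0\le v<M+s:\operatorname{dist}(X_v,A)\le1\}.\tag{7}$$

Now let $t$ be $s$-flat, and suppose that $X[t,t+s]\subset B(X_t,r)$. By (3), the latter condition holds w.o.p. for each $t$. Since $D\ge3$, some coordinate $k$ has a constant value $y$ on this window.

Consider the times $\gamma(v)$ for nonexceptional $v\in[t,t+s)$. If there are any, let $u$ be the smallest. Their positions are within distance $2r+2$ of one another, and none of them is late. So they all lie in $[u,u+L)$. Their $k$-th coordinates belong to $\{y,y+1\}$, and $u$ is not crowded. So there are at most $s^{0.8}$ of them.

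Thus at most $D2^ds^{0.8}\le s/2$ times in $[t,t+s)$ are nonexceptional. Each exceptional time belongs to at most $s$ windows. The number of these $t<M$ is therefore at most twice the number of exceptional times below $M+s$. Now apply (7). ∎

### Good histories

Put $s_M=\lceil M^{0.01}\rceil$. Call a history *$M$-good* if
$$\text{(G1)}\quad|A\cap B(0,M^{0.51})|\le M^{1.1},\qquad\qquad\text{(G2)}\quad f_M(s_M)\le1/\log M .$$
By Lemmas 7 and 8, the empty history is $M$-good for all large $M$.

For $1\le r\le s_M$, the path $X[0,M]$ lies in $B(0,M^{0.51}-r)$ w.o.p. Apply Lemma 3 to the $r$-neighbourhood of $A\cap B(0,M^{0.51})$. For an $M$-good history and any $s\ge1$, this gives
$$\frac1M\,\mathbb E\,\#\{0\le t<M:\ t\text{ is $s$-spread},\ \operatorname{dist}(X_t,A)\le r\}\le Cs^2rM^{-0.13}.\tag{8}$$

**Proposition 9.** *In both cases,*
$$\lim_{s\to\infty}\ \limsup_{M\to\infty}\ \sup_{M\text{-good histories}}f_M(s)=0 .$$

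*Proof.* In Case II, use (G2) and (8). They bound the last term in Lemma 8 by
$$2s/M+2/\log M+Cs_M^2M^{-0.13},$$
which tends to $0$ as $M\to\infty$.

In Case I, let $2\le s<s_M$ and $L=s^{32}$. Every $s$-flat time $t\in[0,M)$ satisfies one of the following:

* $t$ is $s^2$-flat;
* $t<L$;
* $t$ is $s^2$-spread, and $X_t$ is within distance $s$ of $A\cup X[0,t-L]$;
* $t\ge L$ is $s$-flat, and $X[t,t+s]$ avoids $X(-\infty,t-L)$.

The second class has density at most $L/M\le1/s$. By Lemma 4 and (8), the third has expected density at most
$$Cs^4(s^2/L)^{1/6}+Cs^5M^{-0.13}\le C/s .$$
By Lemma 7, applied to the history at time $t-L$, the fourth has expected density at most $C/s$. Hence
$$f_M(s)\le f_M(s^2)+C/s .$$
Iterate along $s,s^2,s^4,\dots$ until the argument is at least $s_M$. By (G2), we get $f_M(s)\le1/\log M+C/s$. ∎

## 6. Convergence of the frequencies

**Proposition 10.** *There is a probability vector $p$ with strictly positive entries such that*
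$$\lim_{M\to\infty}\ \sup_{M\text{-good histories}}\mathbb E\,|Q(M)/M-p|=0 .$$
*Consequently, $X_M/\sqrt M$ converges in law to $N(0,\operatorname{diag}p)$ along any sequence of $M$-good histories with $M\to\infty$.*

*Proof.* Take any sequence of $M_j$-good histories with $M_j\to\infty$. Put
$$g(L)=\limsup_{j\to\infty}\frac1{M_j}\,\mathbb E\,\#\{0\le t<M_j:X_t\in X(-\infty,t-L]\}.$$
By Lemma 4 and (8), we have $g(L)\le\limsup_jf_{M_j}(s)+Cs^2L^{-1/6}$ for every $s$. Proposition 9 therefore gives
$$g(L)\to0\quad\text{as }L\to\infty.\tag{9}$$

Shift the sequence $(\omega_t,a_t)$ by an independent uniform time in $[0,M_j)$, filling in undefined entries arbitrarily. The entries lie in a compact metric space. So a subsequence of these laws converges to a stationary two-sided law. We check that the limit is admissible.

Property (S1) passes to the limit by testing against continuous functions of finitely many entries. Property (S3) follows from Proposition 9. For (S2), fix $k$ and consider the event
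$$\{X[0,k]\cap X[-L,0)=\emptyset,\ \ a_k\ne\hat a_k(\omega_0,\dots,\omega_k)\}.$$
By (2), its probability under the $j$-th shifted law is at most $(k+1)g(L)+o(1)$. It is a continuity set for the limit law. Indeed, $\hat a_k$ almost surely reads only finitely many discrete variables, so it is locally constant at almost every input. Letting $j\to\infty$ and then $L\to\infty$ proves (S2).

In particular, taking empty histories shows that admissible sequences exist. Let $p$ be the vector of Proposition 5. By ergodic decomposition and the ergodic theorem, $Q(k)/k\to p$ in $L^1$ under the limit law.

Up to an error $O(k/M_j)$, the vector $Q(M_j)/M_j$ is the average over $0\le t<M_j$ of $(Q(t+k)-Q(t))/k$. So, along the subsequence,
$$\limsup_j\mathbb E\,|Q(M_j)/M_j-p|\le\mathbb E_{\rm limit}\,|Q(k)/k-p| .$$
Letting $k\to\infty$ proves the convergence, since the original sequence was arbitrary.

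It remains to prove that all $p_k$ are positive. Use the empty history, and choose $L$ with $g(L)<1/2$ by (9). A given point is occupied at no more than $L$ times $t$ with $X_t\notin X(-\infty,t-L]$. Hence, for large $M$,
$$\mathbb E\,\#Y[0,M)\ge\mathbb E\,\#X[0,M)\ge M/(2L).$$
Each $y\in Y[0,M)$ gives a different cube $y+\{0,1\}^d$, which is first entered at a corner time below $M$. A site lies in $2^d$ cubes, so the expected number of these corner times is at least $cM$. By Lemma 6, $\mathbb EQ_k(M+s_0)\ge cM$ for every $k$. Thus $p_k>0$.

The last assertion follows from the martingale central limit theorem. ∎

## 7. Small balls and proofs of the theorems

For $N\le n$, let $\tau(N,n)$ be the first time $t\ge0$ at which the history fails to be $M$-good for some integer $M\in[N,n]$. It is a stopping time.

**Lemma 11.** *For every $\epsilon\in(0,1/4]$, there are $C,N_0$ such that, for $N_0\le N\le t\le n$ and all $x$,*
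$$\mathbb P\big(|X_t-x|\le3\sqrt N,\ \tau(N,n)>t\big)\le C(N/t)^{D/2-\epsilon}.$$

*Proof.* Write $\tau=\tau(N,n)$. Let $K\ge4$ be an integer to be chosen. Let $K^{k_0}$ be the least power of $K$ that is at least $N$, and let $K^{k_1}$ be the greatest power that is at most $t$. If $k_1\le k_0$, then $t<K^2N$ and the bound is trivial. Otherwise, for $k_0\le k\le k_1$, put
$$t_k=t-K^k,\qquad\Phi_k=\exp\big(-|X_{t_k}-x|/K^{k/2}\big).$$
We claim that there is $C_0$, independent of $K$, such that for $N\ge N_0(K)$ and $k>k_0$,
$$\mathbb E[\Phi_{k-1}\mid\mathcal F_{t_k}]\le C_0K^{-D/2}\,\Phi_k\quad\text{on }\{\tau>t_k\}.\tag{10}$$

Put $z=(X_{t_k}-x)/K^{k/2}$ and $\Delta=(X_{t_{k-1}}-X_{t_k})/K^{k/2}$. Then $\Phi_k=e^{-|z|}$ and $\Phi_{k-1}=e^{-\sqrt K|z+\Delta|}$.

If $e^{-|z|}\le K^{-D/2}$, use $\Phi_{k-1}\le e^{-2|z|}e^{2|\Delta|}$. The conditional mean of $e^{2|\Delta|}$ is bounded by (3), so (10) follows.

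Otherwise, $z$ lies in a compact set that depends only on $K$. The history at time $t_k$ is $M$-good for $M=K^k-K^{k-1}\in[N,n]$. Let $G$ be a centred Gaussian vector with covariance $(1-1/K)\operatorname{diag}p$. By Proposition 10, for $N_0$ large, replacing $\Delta$ by $G$ changes the conditional mean by at most $K^{-D}\le K^{-D/2}e^{-|z|}$. The density of $G$ at $w$ is at most $Ce^{-|w|}$, uniformly in $K$. Hence
$$\mathbb Ee^{-\sqrt K|z+G|}\le Ce^{-|z|}\int_{\mathbb R^D}e^{-(\sqrt K-1)|y|}\,dy\le CK^{-D/2}e^{-|z|}.$$
This proves (10).

Choose $K$ with $C_0\le K^\epsilon$. Iterating (10) gives
$$\mathbb E[\Phi_{k_0};\ \tau>t_{k_0}]\le K^{-(k_1-k_0)(D/2-\epsilon)}\le C(N/t)^{D/2-\epsilon}.$$
Finally, (3) gives $\mathbb P(|X_t-x|\le3\sqrt N\mid\mathcal F_{t_{k_0}})\le C\Phi_{k_0}$. ∎

**Corollary 12.** *For $N_0\le N\le n$ and all $x$,*
$$\mathbb P\big(\#\{0\le t\le n:\ t<\tau(N,n),\ |X_t-x|\le\sqrt N\}>N\log^2n\big)\le Ce^{-c\log^2n},\tag{11}$$
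$$\mathbb P\Big(\min_{n\le t\le2n}|X_t|\le\sqrt N\Big)\le2\,\mathbb P(\tau(N,3n)\le3n)+C(N/n)^{1/4}.\tag{12}$$

*Proof.* Use Lemma 11 with $\epsilon=1/4$, so that the exponent is at least $5/4$.

After any stopping time before $\tau(N,n)$, apply the lemma to the current history. The expected number of further visits counted in (11) is at most
$$N+C\sum_{t\ge N}(N/t)^{5/4}\le C_1N .$$
So each further batch of $\lceil2C_1N\rceil$ visits has conditional probability at most $1/2$. This proves (11).

For (12), suppose that $X$ hits $B(0,\sqrt N)$ during $[n,2n]$. By (3), with conditional probability at least $3/4$, it then stays in $B(0,3\sqrt N)$ for $N$ steps. By Markov's inequality and Lemma 11, the probability of $N$ visits to this ball during $[n,3n]$ is at most
$$\mathbb P(\tau(N,3n)\le3n)+C(n/N)(N/n)^{5/4}.$$
This proves (12). ∎

From now on, the walk starts with the empty history.

**Lemma 13 (Case I).** *For every $\alpha\in(0,1)$, w.o.p. $\tau(\lceil n^\alpha\rceil,n)>n$.*

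*Proof.* We first check (G2). Let $E$ be the event that some time in $[0,2n]$ is $\lceil n^{\alpha/100}\rceil$-flat. By Lemma 7, its complement holds w.o.p. For $t\le n$ and $M\in[n^\alpha,n]$, the history at time $t$ satisfies $f_M(s_M)\le\mathbb P(E\mid\mathcal F_t)$. By Doob's inequality, w.o.p. these conditional probabilities are all at most $1/\log n$. So, for every $\alpha$, (G2) holds w.o.p. for all the required $t$ and $M$.

Condition (G1) is automatic for $\alpha=0.95$, since then $|A|\le n\le M^{1.1}$. It remains to show that the lemma for some $\alpha\le0.95$ implies the lemma for $0.95\alpha$.

Put $N=\lceil n^{1.02\alpha}\rceil$. By hypothesis, $\tau(N,n)>n$ w.o.p. By (11) and a union bound, w.o.p. every ball of radius $\sqrt N$ centred in $B(0,n)$ contains at most $N\log^2n$ points of $X[0,n]$. For $n^{0.95\alpha}\le M\le n^\alpha$ and large $n$,
$$M^{0.51}\le\sqrt N,\qquad N\log^2n\le n^{1.045\alpha}\le M^{1.1}.$$
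So (G1) holds for these $M$ at all times up to $n$. Larger $M$ are covered by the hypothesis. ∎

### Proof of Theorem 1

**(a) and (b).** Fix $\eta>0$. Cut $[0,n)$ into blocks of length $M=\lceil\sqrt n\rceil$ and a shorter remainder. The variables
$$\xi_j=\Big|\frac{Q((j+1)M)-Q(jM)}M-p\Big|$$
lie in $[0,1]$. By Lemma 13 and Proposition 10, w.o.p. $\mathbb E[\xi_j\mid\mathcal F_{jM}]\le\eta$ for all blocks. Apply Azuma's inequality to the differences $\xi_j-\mathbb E[\xi_j\mid\mathcal F_{jM}]$. It follows that $|Q(n)/n-p|\le3\eta$ w.o.p.

By Borel–Cantelli, $Q(n)/n\to p$ almost surely. This gives (a), with $\theta_i=\sum_{k\in I_i}p_k>0$. By symmetry, $p_k=\theta_i/d_i$ for $k\in I_i$. The martingale central limit theorem gives (b).

**(c).** For any small $\alpha,\epsilon>0$, Lemmas 11 and 13 give
$$\sup_x\mathbb P(S_n=x)\le Cn^{-(1-\alpha)(d/2-\epsilon)} .$$
This is the first upper bound. Summing over times gives the second.

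For the lower bounds, use (3) and (a). For large $n$, with probability at least $1/2$, the set $S[n,2n]$ lies in $B(0,C\sqrt n)$ and has at least $\theta_1n/2$ points. Averaging over the $O(n^{d/2})$ sites of this ball gives
$$\sup_x\mathbb P(S_n=x)\ge cn^{-d/2},\qquad\sup_x\mathbb P(x\in S[n,2n])\ge cn^{1-d/2}.$$

**(d).** Fix $\alpha\in(0,1)$, and take $N=\lceil n^\alpha\rceil$ in (12). By Lemma 13, the right side is summable along $n=2^k$. Since $\alpha$ is arbitrary, Borel–Cantelli gives $|S_n|\ge n^{1/2-o(1)}$ almost surely. The matching upper bound follows from (3). ∎

### Proof of Theorem 2

Put $N=\lceil n^{0.9999}\rceil$, and let $Z$ count the $s_N$-flat times in $[0,6n)$. Lemma 8, with $A=\emptyset$, gives
$$\mathbb EZ\le CnN^{-1/2000}.$$

Let $t\le3n$ and $M\in[N,3n]$, with $n$ large. The history at time $t$ satisfies (G1), because $3n\le M^{1.1}$. It also satisfies $f_M(s_M)\le\mathbb E[Z\mid\mathcal F_t]/N$. By Doob's inequality,
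$$\mathbb P(\tau(N,3n)\le3n)\le\frac{\log(3n)}N\,\mathbb EZ\le CnN^{-1.0005}\log n\le Cn^{-0.0003}.$$

So the right side of (12) is summable along $n=2^k$. By Borel–Cantelli, $|X_t|\to\infty$ almost surely. The projection of $S$ on the first $d-1$ coordinates follows the path of $X$, with a finite pause at each step. Hence it also tends to infinity. ∎
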